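\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\comp}{\operatorname{comp}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Complex}{\mathbb{C}}
\newcommand{\Integers}{\mathbb{Z}}
\newcommand{\Sphere}{\mathbb{S}}
\newcommand{\mcc}{\mathcal{C}}
\newcommand{\mce}{\mathcal{E}}
\newcommand{\mch}{\mathcal{H}}
\newcommand{\mcp}{\mathcal{P}}
\newcommand{\mct}{\mathcal{T}}

\title[Sharp lower bounds for resonance counting functions]
{Sharp lower bounds for resonance counting functions for potentials
without a fixed sign in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

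\begin{document}

\begin{abstract}
Let $d$ be even and let $V$ be a nonzero, bounded, compactly supported
potential on $\Real^d$. Suppose either that $V(-x)=\overline{V(x)}$, or
that $V$ is positive on a closed shell, nonnegative outside it and
arbitrary inside it. We prove that on each nonphysical sheet
$-\Delta+V$ has at least $cr^d$ resonances of modulus at most $r$, for
all large $r$. This matches the upper bound, and it applies in
particular to every nonzero even real potential. The resonances we find
lie in sectors away from the real and imaginary axes.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we prove lower bounds of the optimal size $r^d$ for the
number of resonances of a Schr\"odinger operator on each nonphysical
sheet, when the dimension $d$ is even. Christiansen \cite{chfixed} showed
that the counting functions have order of growth $d$ if the potential has
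a fixed sign and is bounded away from zero on a ball. For centrally
symmetric real potentials we remove both of these hypotheses. For
potentials with no symmetry we need a sign condition only on and outside
a shell. In both cases we replace the order of growth by a bound which
holds for every large radius.

For $V\in L^\infty_{\comp}(\Real^d;\Complex)$ put
$R_V(\lambda)=(-\Delta+V-\lambda^2)^{-1}$, $0<\arg\lambda<\pi$. As $d$ is
even, the cut-off resolvent continues meromorphically to the logarithmic
cover $\Lambda$ of $\Complex\setminus\{0\}$, and its poles are the
resonances. Write
$$\Lambda_m=\{\lambda\in\Lambda:\ m\pi<\arg\lambda<(m+1)\pi\},\qquad
m\in\Integers,$$
so that $\Lambda_0$ is the physical sheet, and let $n_{m,V}(r)$ count the
resonances in $\Lambda_m$ with $|\lambda|\le r$. Resonances and zeros are
always counted with multiplicity.

The upper bound $n_{m,V}(r)=O(r^d)$ is due to Vodev \cite{vodev1,vodev2},
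and Cunningham \cite{cunningham} found the sharp constant for the
integrated counting function of potentials supported in a given ball.
The lower bounds for general real potentials in
\cite{sabarreto,chen,chrigid} are of roughly logarithmic size, and they
count many sheets together. Much more is known generically. Christiansen
and Hislop \cite{chhigeneric} proved that
\begin{equation}\label{eq:order}
\limsup_{r\to\infty}\frac{\log n_{m,V}(r)}{\log r}=d,\qquad m\neq0,
\end{equation}
for generic $V$, and that $n_{m,V}(r)\geq c_mr^d$ for large $r$ if $V$ is
a positive multiple of the characteristic function of a ball. Cunningham
\cite{cunningham} obtained asymptotics for these step potentials and,
outside a pluripolar set, for analytic families through them which are
supported in the same ball. The earlier result closest to ours is
\cite[Theorem 1.1]{chfixed}: the equality \eqref{eq:order} holds if
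$\pm V$ is bounded below by a positive multiple of the characteristic
function of a ball. For obstacles, see \cite{chobstacle,chsharp}.

Our main result is as follows.

\begin{thm}\label{thm:main}
Let $d\geq2$ be even and let $V\in L^\infty_{\comp}(\Real^d;\Complex)$ be
nonzero. Assume one of the following.
\begin{itemize}
\item[(A)] For some $x_0\in\Real^d$, $V(2x_0-x)=\overline{V(x)}$ almost
everywhere.
\item[(B)] There are a bounded open set $G$, possibly empty, a number
$\epsilon\in(0,1]$ and a choice of sign such that
$\pm\Re V\geq\epsilon|V|$ almost everywhere outside $G$, and $V\neq0$
almost everywhere in a neighborhood of $\partial G$.
\end{itemize}
Then there is a $\delta>0$, depending only on $V$, such that
$$n_{m,V}(r)\geq(\delta r)^d\qquad\text{for all }
m\in\Integers\setminus\{0\}\text{ and all }r\geq|m|/\delta.$$
More precisely, for these $m$ and $r$ there are at least $(\delta r)^d$
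resonances in each of the two components of
$$\Big\{\lambda\in\Lambda_m:\ \delta r\le|\lambda|\le r,\quad
\delta\le\big|\arg\lambda-(m+\tfrac12)\pi\big|\le\tfrac\pi2-\delta\Big\}.$$
\end{thm}

With Vodev's bound, this shows that $n_{m,V}(r)$ is comparable to $r^d$
as $r\to\infty$. Condition (A) holds for every even real potential,
whatever its sign changes, support or regularity. For $x_0=0$ it says that
the Fourier transform of $V$ is real, a property often called
$\mathcal{PT}$-symmetry. Thus it also covers $i$ times any odd real
potential. Condition (B) with $G=\emptyset$ holds for every real potential
of one sign, so the theorem contains that of \cite{chfixed}, with no ball
required. If $G\neq\emptyset$, the values of $V$ in $G$ away from
$\partial G$ are unrestricted. This gives an explicit form of the density
theorem \cite[Theorem 1.2]{chfixed}.

\begin{thm}\label{thm:dense}
Let $d\geq2$ be even and $V_0\in L^\infty_{\comp}(\Real^d;\Complex)$. Let
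$0\le w\in L^\infty_{\comp}(\Real^d)$ be nonzero, and positive almost
everywhere in a neighborhood of $\supp V_0$. Then the conclusion of
Theorem \ref{thm:main} holds for $V_0+tw$ whenever $\Re t\neq0$. In
particular, it holds on a dense subset of $C_c^\infty(X;\Real)$ and of
$C_c^\infty(X;\Complex)$ for every nonempty open $X\subset\Real^d$.
\end{thm}

The particular symmetry in (A) matters, as the examples of \cite{chex}
show. If $V(x)=v(|x|)(x_1+ix_2)^k$ with $k\geq1$ and $v$ real, bounded and
compactly supported, then there are no resonances on $\Lambda$. Indeed,
rotations in the $(x_1,x_2)$-plane show that the spectrum of the compact
cut-off operator $VR_0(\lambda)$ is rotation invariant, hence equal to
$\{0\}$. The case $k=2$ shows that the complex conjugation in (A) cannot
be omitted. The case $k=1$ shows that if $O\neq\pm I$ is an orthogonal
involution, then some nonzero $V$ with $V\circ O=\overline V$ has no
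resonances on $\Lambda$. So only two such symmetries can force resonances
to exist. Theorem \ref{thm:main} settles the case $O=-I$. The case $O=I$,
that of an arbitrary real potential, is not settled here.

As in \cite{chfixed}, we estimate from below on the imaginary axis a
determinant whose zeros give the resonances. The use of this axis, and of
monotonicity in the scatterer, goes back to Lax and Phillips \cite{lp}
and Vasy \cite{vasy}. Those arguments end in a comparison with a ball,
which is not available when $V$ changes sign. Our substitute is
Proposition \ref{p:singular}, which shows that for \emph{every} nonzero
potential the scattering matrix has many exponentially large singular
values on the imaginary axis. Its proof starts from the Born approximation
at one real frequency and uses subharmonicity; no special functions are
needed. The hypotheses (A) and (B) enter only in passing from singular
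values to the determinant. Sign conditions imposed only near a boundary
are familiar from the theory of transmission eigenvalues \cite{sylvester}.

Throughout, $C$ and $c$ denote positive constants whose values may change.
They never depend on $m$.

\section{Complex-analytic preliminaries}

The goal of this section is Proposition \ref{p:zeros}, which turns growth
along the imaginary axis into a lower bound for the number of zeros. We
begin with two lemmas. The first joins two subharmonic functions which
nearly agree along the real axis. We write $y=\Im\lambda$ and
$\langle y\rangle=(1+y^2)^{1/2}$.

\begin{lemma}\label{l:glue}
Let $D\subset\Complex$ be open, and let $D'$ be the set of points at
distance greater than $1$ from $\Complex\setminus D$. Let $u_+$ be
subharmonic in $D\cap\{y>-2\}$ and $u_-$ subharmonic in $D\cap\{y<2\}$.
Suppose that $u_+=u_-+h$ in $D\cap\{|y|<2\}$, where $h$ is harmonic and
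$|h|\le A$. Then there is a subharmonic function $\phi$ on $D'$ such that
$$u_\pm\le\phi\le u_\pm+CA\langle y\rangle\quad\text{on }
D'\cap\{\pm y\geq0\},$$
and $\Delta\phi\geq\Delta u_+$ on $D'\cap\{y>0\}$. Here $C$ is an absolute
constant.
\end{lemma}

\begin{proof}
Fix $\eta\in C^\infty(\Real;[0,1])$ with $\eta(y)=0$ for $y\le-1/2$ and
$\eta(y)=1$ for $y\geq1/2$. Set $\phi=u_-+\eta(y)h+C'A\langle y\rangle$
for $|y|<2$, and $\phi=u_\pm+C'A\langle y\rangle$ for $\pm y>1/2$. These
definitions are consistent. The function
$\Delta(\eta h)=\eta''h+2\eta'\partial_yh$ is supported in $|y|\le1/2$. By
the gradient estimate for harmonic functions, on $D'$ it is bounded by an
absolute constant times $A$. Since
$\Delta\langle y\rangle=\langle y\rangle^{-3}$, all the assertions hold if
$C'\geq1$ is a sufficiently large absolute constant.
\end{proof}

\begin{lemma}\label{l:quadrant}
Let $0<a<b$ and $\tau>0$. Let $f$ be holomorphic near
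$\{\Im\lambda\geq0,\ |\lambda|\geq a\}$, with
$|f(\lambda)|\le e^{\tau\Im\lambda}$ on this set. If $|\lambda|\geq a$ and
$0\le\Im\lambda\le|\Re\lambda|$, then
$$\log|f(\lambda)|\le\frac1\pi\int_a^b\log^+|f(i\sigma)|\,
\frac{d\sigma}{\sigma}+\tau a+\frac{\tau|\lambda|^2}{b}.$$
\end{lemma}

\begin{proof}
The case of real $\lambda$ is trivial. After replacing $f$ by
$\overline{f(-\overline\lambda)}$ if necessary, we may work in the open
first quadrant. There the Poisson integral
$$p(\lambda)=\int_a^\infty
\frac{2\sigma\Im(\lambda^2)}{\pi|\lambda^2+\sigma^2|^2}
\log^+|f(i\sigma)|\,d\sigma$$
is harmonic and nonnegative, with boundary value $\log^+|f(i\sigma)|$ at
$i\sigma$ for $\sigma>a$. On the part of the quadrant where $|\lambda|>a$,
the subharmonic function $\log|f|-p-\tau a$ is at most $\tau|\lambda|$,
and its upper limit at each finite boundary point is nonpositive. The
quadrant has opening $\pi/2$, so this function is nonpositive by the
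Phragm\'en--Lindel\"of principle.

If $\Im\lambda\le\Re\lambda$, then
$|\lambda^2+\sigma^2|^2\geq|\lambda|^4+\sigma^4$. Hence the kernel is at
most $1/(\pi\sigma)$, and also at most $|\lambda|^2\sigma^{-3}$. Use the
first bound for $\sigma\le b$. For $\sigma>b$ use the second, together
with $\log^+|f(i\sigma)|\le\tau\sigma$.
\end{proof}

For $s\geq4$ let
$$\Omega(s)=\{\lambda\in\Complex:\ |\lambda|>s,\ \Im\lambda>-2\}.$$

\begin{prop}\label{p:zeros}
Let $d\geq2$ be even, $C_0\geq4$, $c_0>0$ and $M>1$. There is a
$\delta>0$, depending only on these numbers, with the following property.
Let $\mu\geq1$, let $F$ be holomorphic in $\Omega(C_0\mu)$, and let
$\Sigma\geq0$ be measurable on $(C_0\mu,\infty)$. Suppose that, for
$\lambda\in\Omega(C_0\mu)$ and $\sigma,s>C_0\mu$,
\begin{itemize}
\item[(i)] $\log|F(\lambda)|\le C_0|\lambda|^d$;
\item[(ii)] $\big|\log|F(\lambda)|\big|\le C_0\mu|\lambda|^{d-2}$ if
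$|\Im\lambda|<2$;
\item[(iii)] $\log|F(i\sigma)|\geq\Sigma(\sigma)-C_0\mu\sigma^{d-1}$;
\item[(iv)] $\int_s^{Ms}\Sigma(\sigma)\sigma^{-d-1}d\sigma\geq c_0$.
\end{itemize}
Then, for $r\geq\mu/\delta$, $F$ has at least $(\delta r)^d$ zeros in each
of the two components of
$\{\delta r\le|\lambda|\le r,\ \delta\le|\arg\lambda-\pi/2|\le\pi/2-\delta\}$.
\end{prop}

\begin{proof}
Constants in this proof depend only on $d,C_0,c_0,M$. Put $u=\log|F|$ and
$A_s=\{s\le|\lambda|\le2s,\ \Im\lambda>0\}$. We first show that for
$s\geq4C_0\mu$,
\begin{equation}\label{eq:annulus}
\int_{A_s}|u|\le C_1s^{d+2},\qquad
\#\{\text{zeros of $F$ in }A_s\}\le C_1s^d,
\end{equation}
where the integral is with respect to area. Apply Lemma \ref{l:glue} with
$D=\{s/4<|\lambda|<4s\}$, $u_+=u$, $u_-=0$ and $A=C_0\mu(4s)^{d-2}$. The
function $v(z)=s^{-d}\phi(sz)$ is subharmonic in $\{1/2<|z|<3\}$, is
bounded above by a constant because $\mu\le s$, and is nonnegative where
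$\Im z\le0$. A sequence of subharmonic functions on a domain which is
uniformly bounded above either tends to $-\infty$ locally uniformly or has
a subsequence converging in $L^1_{\rm loc}$
\cite[Theorem 4.1.9]{hormander}. So the functions $v$ form a bounded set
in $L^1_{\rm loc}$, and consequently the positive measures $\Delta v$ have
uniformly bounded mass on $\{1\le|z|\le2\}$. On $A_s$ we have
$|\phi-u|\le Cs^d$ and $\Delta\phi\geq\Delta u$, which proves
\eqref{eq:annulus}.

Since $\overline{F(-\overline\lambda)}$ satisfies the same hypotheses as
$F$, it suffices to consider the zeros $\lambda_j$ in the first quadrant.
We use a smoothed version of Carleman's formula \cite[Chapter V]{levin}.
Let $n\geq3$ be an integer, to be chosen, and suppose that
$a=2^{-n}r\geq4C_0\mu$. Take $\kappa\in C_c^\infty((a,r);[0,1])$ equal to
$1$ on $[2a,r/2]$, with
$|\rho\kappa'(\rho)|+|\rho^2\kappa''(\rho)|\le C$, and set
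$$\psi(\rho e^{i\theta})=\kappa(\rho)\rho^{-d}
\sin\big(d(\tfrac\pi2-\theta)\big),\qquad0\le\theta\le\tfrac\pi2.$$
Because $d$ is even, $\psi$ vanishes on both edges of the quadrant. By
(ii) and (iii), $F$ has no zeros on the edges. Green's formula gives
$$2\pi\sum_j\psi(\lambda_j)=
d\int_a^r\kappa(\rho)\,
\frac{u(i\rho)-(-1)^{d/2}u(\rho)}{\rho^{d+1}}\,d\rho
+\int_{0<\theta<\pi/2}u\,\Delta\psi.$$
The function $\Delta\psi$ is $O(\rho^{-d-2})$ and vanishes for
$2a\le\rho\le r/2$. By \eqref{eq:annulus}, the last integral is therefore
bounded independently of $n$. By (ii) and (iii), the first integral is at
least $\int_{2a}^{r/2}\Sigma(\rho)\rho^{-d-1}d\rho-C$. Thus (iv) yields
$$\sum_j\psi(\lambda_j)\geq c_2n-C_2,$$
with $c_2>0$ and $C_2$ independent of $n$.

A zero whose argument is within $\delta_1$ of $0$ or $\pi/2$ has
$|\psi(\lambda_j)|\le d\delta_1|\lambda_j|^{-d}$. By \eqref{eq:annulus},
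all such zeros contribute at most $d\delta_1C_1n$ to the sum. Fix
$\delta_1\in(0,\pi/4)$ with $d\delta_1C_1\le c_2/2$, and then fix $n$ with
$c_2n/2-C_2\geq1$. The remaining zeros in $a\le|\lambda|\le r$ contribute
at least $1$, and each contributes at most $a^{-d}$. So there are at least
$a^d$ of them, and we may take $\delta=\min(\delta_1,2^{-n}/(4C_0))$.
\end{proof}

\section{The scattering matrix and a determinant vanishing at the
resonances}\label{s:det}

From now on $d\geq2$ is even. In this section
$V\in L^\infty_{\comp}(\Real^d;\Complex)$ is arbitrary, with support in
$B=\{|x|<R\}$. We regard $V$ and the cut-off free resolvent, still written
$R_0(\lambda)$, as operators on $L^2(B)$. We identify $\Omega(s)$ with a
subset of $\Lambda$ by requiring $-\pi/2<\arg\lambda<3\pi/2$.

The singular values of a compact operator $A$ are
$s_1(A)\geq s_2(A)\geq\cdots$, and $\|A\|_1$, $\|A\|_2$ are its trace and
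Hilbert--Schmidt norms. We put
$$L(A)=\sum_j\log^+s_j(A).$$
We freely use standard properties of singular values and Fredholm
determinants, such as $|\det(I+A)|\le\prod_j(1+s_j(A))$; see \cite{simon}.

For $\lambda\in\Complex$ define $E(\lambda):L^2(\Sphere^{d-1})\to L^2(B)$
by
$$E(\lambda)f(x)=\int_{\Sphere^{d-1}}e^{i\lambda x\cdot\omega}
f(\omega)\,d\omega.$$
If $Jf(\omega)=f(-\omega)$, then $E(-\lambda)=E(\lambda)J$. With
$\alpha_d=(2\pi)^{1-d}/2$, the values of the free resolvent on different
sheets are related by
\begin{equation}\label{eq:jump}
R_0(e^{im\pi}\lambda)=R_0(\lambda)-imT(\lambda),\qquad
T(\lambda)=\alpha_d\lambda^{d-2}E(\lambda)E(\overline\lambda)^*.
\end{equation}
Set
\begin{gather*}
W(\lambda)=(I+VR_0(\lambda))^{-1}V,\qquad
K(\lambda)=K_V(\lambda)=
-i\alpha_d\lambda^{d-2}E(\overline\lambda)^*W(\lambda)E(\lambda),\\
F_m(\lambda)=F_{m,V}(\lambda)=\det(I-imW(\lambda)T(\lambda))
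=\det(I+mK(\lambda)).
\end{gather*}
Then $I+K(\lambda)$ is the scattering matrix. By \eqref{eq:jump},
\begin{equation}\label{eq:factor}
I+VR_0(e^{im\pi}\lambda)=(I+VR_0(\lambda))(I-imW(\lambda)T(\lambda)).
\end{equation}
The resonances are, with multiplicity, the points at which $I+VR_0$ is not
invertible. Consequently, if $I+VR_0(\lambda)$ is invertible, the
multiplicity of $e^{im\pi}\lambda$ as a resonance equals the order of
vanishing of $F_m$ at $\lambda$. For this reduction see
\cite[Section 2]{chhigeneric}, \cite[Section 3]{chfixed} and
\cite[Section 2]{cunningham}; our signs are those of the last reference.

From \eqref{eq:factor} we get
$W(e^{im\pi}\lambda)=(I-imW(\lambda)T(\lambda))^{-1}W(\lambda)$. Moreover,
$E(\overline\lambda)^*(I-imWT)=(I+mK)E(\overline\lambda)^*$. Taking
$m=-1$, we obtain the identity of meromorphic functions on $\Lambda$
\begin{equation}\label{eq:continue}
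K(e^{-i\pi}\lambda)=J(I-K(\lambda))^{-1}K(\lambda)J;
\end{equation}
compare \cite[Proposition 2.1]{chhiremarks}.

The estimates in the next two lemmas are of the kind used to prove upper
bounds on the number of resonances, as in \cite{zworski,froese}.

\begin{lemma}\label{l:norms}
For $|\lambda|\geq1$,
\begin{equation}\label{eq:Enorm}
\|E(\lambda)\|\le C|\lambda|^{-(d-1)/2}e^{R|\Im\lambda|},\qquad
\|E(\lambda)\|_2\le Ce^{R|\Im\lambda|}.
\end{equation}
There is an $r_0\geq4$ such that on $\Omega(r_0)$ the operator
$I+VR_0(\lambda)$ is invertible, $\|W(\lambda)-V\|\le C/|\lambda|$, and
$K$ is a holomorphic trace class family with
\begin{equation}\label{eq:Knorm}
\|K(\lambda)\|\le C|\lambda|^{-1}e^{2R|\Im\lambda|},\qquad
\|K(\lambda)\|_1\le C|\lambda|^{d-2}e^{2R|\Im\lambda|}.
\end{equation}
Moreover, for $m\neq0$,
\begin{equation}\label{eq:strip}
\big|\log|F_m(\lambda)|\big|\le C|m||\lambda|^{d-2}\quad\text{if }
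\lambda\in\Omega(r_0|m|)\text{ and }|\Im\lambda|<2.
\end{equation}
\end{lemma}

\begin{proof}
The Hilbert--Schmidt bound follows from the kernel of $E(\lambda)$. We
use the standard estimate $\|R_0(\lambda)\|\le C/|\lambda|$ for
$0\le\arg\lambda\le\pi$, $|\lambda|\geq1$; see \cite{agmon} or
\cite[Section 5]{chfixed}. With \eqref{eq:jump} it gives the first bound
in \eqref{eq:Enorm} for real $\lambda$. Thus
$(\lambda+i)^{(d-1)/2}e^{iR\lambda}E(\lambda)$ is bounded on $\Real$. It
is holomorphic and polynomially bounded in the upper half plane, so it is
bounded there. Since $E(-\lambda)=E(\lambda)J$, this proves
\eqref{eq:Enorm}.

Now $\|T(\lambda)\|\le C/|\lambda|$ for $|\Im\lambda|<2$,
$|\lambda|\geq1$. By \eqref{eq:jump} with $m=\pm1$, the bound on $R_0$
extends to all of $\Omega(4)$. A Neumann series gives the assertions about
$W$, and \eqref{eq:Knorm} follows from \eqref{eq:Enorm}. Finally, if $r_0$
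is large, then $\|mK(\lambda)\|\le1/2$ in the region in \eqref{eq:strip},
so that $\big|\log|F_m|\big|\le2\|mK\|_1$ there.
\end{proof}

\begin{lemma}\label{l:decay}
Fix $C'>0$. Let $|\lambda|\geq1$ and $A=A_1E(\lambda)A_2$, where
$\|A_1\|\|A_2\|\le e^{C'|\lambda|}$. Then, for $t\geq1$,
$$\sum_j\min(1,s_j(A))\le C|\lambda|^{d-1},\qquad
\sum_j\log(1+ts_j(A))\le C(|\lambda|+\log t)^d.$$
In particular, these bounds hold for $A=K(\lambda)$,
$\lambda\in\Omega(r_0)$.
\end{lemma}

\begin{proof}
For $x\in B$ and an integer $l\geq0$,
\begin{equation}\label{eq:taylor}
\Big|e^{i\lambda x\cdot\omega}-\sum_{n<l}
\frac{(i\lambda x\cdot\omega)^n}{n!}\Big|
\le\sum_{n\geq l}\frac{(R|\lambda|)^n}{n!}\le e^{eR|\lambda|-l}.
\end{equation}
The restrictions to $\Sphere^{d-1}$ of the polynomials of degree less than
$l$ form a space of dimension at most $Cl^{d-1}$. So $E(\lambda)$ is
within $Ce^{eR|\lambda|-l}$ of an operator of rank at most $Cl^{d-1}$. It
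follows that $s_j(A)\le\exp(C|\lambda|-cj^{1/(d-1)})$ for all $j$. Put
$\ell=C|\lambda|+\log t$. There are $O(\ell^{d-1})$ indices with
$cj^{1/(d-1)}\le2\ell$, and for each of them $ts_j(A)\le e^\ell$. The sum
of $ts_j(A)$ over the other indices is $O(1)$. This gives the second
bound, and for $t=1$ it gives the first.
\end{proof}

\section{Lower bounds on the singular values of $K(i\sigma)$ for an
arbitrary potential}

This section is devoted to the following proposition, in which neither
(A) nor (B) is assumed.

\begin{prop}\label{p:singular}
Let $V\in L^\infty_{\comp}(\Real^d;\Complex)$ be nonzero. There are
$c_0>0$ and $M>1$ such that, for all sufficiently large $s$,
$$\int_s^{Ms}L(K(i\sigma))\,\sigma^{-d-1}d\sigma\geq c_0.$$
\end{prop}

By a \emph{minor} of order $k$ we mean a function
$\det(Q^*K(\lambda)P)$, where $P,Q:\Complex^k\to L^2(\Sphere^{d-1})$ are
isometries independent of $\lambda$. It is holomorphic in $\Omega(r_0)$,
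and its modulus is at most $\prod_{j\le k}s_j(K(\lambda))$. At any one
given point, equality can be arranged by the choice of $P$ and $Q$.

We first find a minor of large order which is not too small at
$\lambda=r$. Any minor of this order is extremely small at much lower
frequencies, and so this one has to be extremely large somewhere else.

\begin{lemma}\label{l:born}
There is a $c_1>0$ such that for every large $r$ there is a minor $f$ of
order $k\geq c_1r^{d-1}$ with $\log|f(r)|\geq-Cr^{d-1}\log r$.
\end{lemma}

\begin{proof}
The operator $K^0=-i\alpha_dr^{d-2}E(r)^*VE(r)$ has kernel
$-i\alpha_dr^{d-2}\widehat V(r(\omega-\omega'))$, where
$\widehat V(\xi)=\int e^{-ix\cdot\xi}V(x)dx$. The image of the measure
$d\omega\,d\omega'$ under $(\omega,\omega')\mapsto\omega-\omega'$ is a
positive multiple of $|\xi|^{-1}(4-|\xi|^2)^{(d-3)/2}d\xi$ on $|\xi|<2$.
Since $\widehat V\not\equiv0$, for large $r$ we get
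$$\|K^0\|_2^2\geq cr^{2d-4}\int_{|\xi|\le1}|\widehat V(r\xi)|^2
\frac{d\xi}{|\xi|}
=cr^{d-3}\int_{|\xi|\le r}|\widehat V(\xi)|^2\frac{d\xi}{|\xi|}
\geq c'r^{d-3}.$$
By Lemma \ref{l:norms},
$$\|K(r)-K^0\|_2\le Cr^{d-2}\|E(r)\|\,\|W(r)-V\|\,\|E(r)\|_2
\le Cr^{(d-5)/2}.$$
Let $k$ be the number of singular values of $K(r)$ which are at least
$\gamma/r$, where $\gamma>0$. Then \eqref{eq:Knorm} gives
$$cr^{d-3}\le\|K(r)\|_2^2\le k\|K(r)\|^2+\frac\gamma r\|K(r)\|_1
\le Ckr^{-2}+C\gamma r^{d-3}.$$
For a small fixed $\gamma$ this implies $k\geq c_1r^{d-1}$. Also
$k\le(r/\gamma)\|K(r)\|_1\le Cr^{d-1}$. Now choose a minor of order $k$
with $|f(r)|\geq(\gamma/r)^k$.
\end{proof}

\begin{lemma}\label{l:point}
There are $\delta_0,c>0$ such that for every large $r$ there is a point
$\lambda_*$ with
$$\delta_0r\le|\lambda_*|\le2r,\qquad0\le\Im\lambda_*\le|\Re\lambda_*|,
\qquad L(K(\lambda_*))\geq cr^d.$$
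\end{lemma}

\begin{proof}
Let $f_+(\lambda)=\det(Q^*K(\lambda)P)$ be the minor of order $k$ from
Lemma \ref{l:born}, and let $D=\{r_0<|\lambda|<3r,\ \Re\lambda>0\}$. The
continuation of $f_+$ to the lower part of $D$ may have poles, which we
remove as follows. If $\lambda\in D$ and $\Im\lambda<2$, then $-\lambda$
lies in $\Omega(r_0)$ and represents the point $e^{i\pi}\lambda$ of
$\Lambda$. For such $\lambda$ let $f_-(\lambda)$ be the coefficient of
$z^k$ in the entire function
\begin{equation}\label{eq:poly}
z\longmapsto\det\big(I-K(-\lambda)+zK(-\lambda)JPQ^*J\big).
\end{equation}
Then $f_-$ is holomorphic in $D\cap\{\Im\lambda<2\}$. If
$|\Im\lambda|<2$, then $I-K(-\lambda)$ is invertible by \eqref{eq:strip}.
By \eqref{eq:continue}, the determinant \eqref{eq:poly} is then equal to
$F_{-1}(-\lambda)\det(I_k+zQ^*K(\lambda)P)$. Hence
$$f_-(\lambda)=F_{-1}(-\lambda)f_+(\lambda)\qquad
\text{on }D\cap\{|\Im\lambda|<2\}.$$
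In view of \eqref{eq:strip}, Lemma \ref{l:glue} applies to
$u_\pm=\log|f_\pm|$ with $A=Cr^{d-2}$. It gives a subharmonic function
$\phi$ on $D'$ with
\begin{equation}\label{eq:philow}
\phi(r)\geq\log|f_+(r)|\geq-Cr^{d-1}\log r.
\end{equation}

Let $t\geq1$. We have
$|f_+(\lambda)|\le t^{-k}\prod_j(1+ts_j(K(\lambda)))$. For $|z|=t$ we have
$\|I-zJPQ^*J\|\le2t$, so Cauchy's estimate for \eqref{eq:poly} gives
$|f_-(\lambda)|\le t^{-k}\prod_j(1+2ts_j(K(-\lambda)))$. Write
$\tilde\lambda=\lambda$ if $\Im\lambda\geq0$, and $\tilde\lambda=-\lambda$
otherwise. Then for $\lambda\in D'$,
\begin{equation}\label{eq:phiup}
\phi(\lambda)\le-k\log t+\sum_j\log\big(1+2ts_j(K(\tilde\lambda))\big)
+Cr^{d-1}.
\end{equation}
If $|\lambda|=\delta_0r$, take $t=e^{\delta_0r}$ and use Lemma
\ref{l:decay} to obtain
$$\phi(\lambda)\le-c_1\delta_0r^d+C(2\delta_0r+1)^d+Cr^{d-1},$$
with $C$ independent of $\delta_0$. As $d\geq2$, we can fix
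$\delta_0\in(0,1/2)$ so small that the right side is at most
$-c_1\delta_0r^d/2$ for all large $r$.

Let $S=\{\delta_0<|z|<2,\ |\arg z|<\pi/4\}$, so that
$r\overline S\subset D'$ for large $r$. Let $\nu\in(0,1)$ be the harmonic
measure in $S$, at the point $1$, of the arc $|z|=\delta_0$. The
two-constants theorem gives
$$\phi(r)\le-\nu c_1\delta_0r^d/2+(1-\nu)\max_{r\overline S}\phi.$$
Comparing with \eqref{eq:philow}, we find a point $\lambda\in r\overline S$
with $\phi(\lambda)\geq cr^d$. Put $\lambda_*=\tilde\lambda$ and apply
\eqref{eq:phiup} with $t=1$. Since $\log(1+2s)\le\log^+s+2\min(1,s)$ for
$s\geq0$, Lemma \ref{l:decay} gives
$cr^d\le L(K(\lambda_*))+Cr^{d-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:singular}]
Take $r$ large and $\lambda_*$ as in Lemma \ref{l:point}. Let $n$ be the
number of singular values of $K(\lambda_*)$ which are at least $1$. By
Lemma \ref{l:decay}, $n\le Cr^{d-1}$. Choose a minor $f$ of order $n$ with
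$\log|f(\lambda_*)|=L(K(\lambda_*))$. Throughout $\Omega(r_0)$ we have
$\log^+|f(\lambda)|\le L(K(\lambda))$. By \eqref{eq:Knorm}, we also have
$|f(\lambda)|\le e^{2Rn\Im\lambda}$ when $\Im\lambda\geq0$ and $|\lambda|$
exceeds a constant depending only on $V$.

Let $N\geq1/\delta_0$. For large $r$, Lemma \ref{l:quadrant} with $a=r/N$,
$b=Nr$ and $\tau=2Rn$ gives
$$cr^d\le\frac1\pi\int_{r/N}^{Nr}L(K(i\sigma))\frac{d\sigma}\sigma
+\frac{Cr^d}N,$$
where $c$ and $C$ do not depend on $N$. Fix $N$ with $C/N\le c/2$. Since
$\sigma^{-d}\geq(Nr)^{-d}$ on the interval of integration, the proposition
follows with $s=r/N$ and $M=N^2$.
\end{proof}

\section{Lower bounds on $F_{m,V}(i\sigma)$ when $V$ satisfies (A) or (B)}

We now pass from singular values to the determinant.

\begin{prop}\label{p:det}
Let $V$ be as in Theorem \ref{thm:main}. After a translation of $V$, there
are a nonzero $V_1\in L^\infty_{\comp}(\Real^d;\Complex)$ and a constant
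$C$ such that
$$\log|F_{m,V}(i\sigma)|\geq L(K_{V_1}(i\sigma))-C|m|\sigma^{d-1}$$
for all $m\in\Integers\setminus\{0\}$ and $\sigma\geq C|m|$.
\end{prop}

In this section all operators are evaluated at $\lambda=i\sigma$ with
$\sigma$ large, and we omit this argument. The number
$\beta=\alpha_d(i\sigma)^{d-2}$ is real because $d$ is even. Since
$E(-i\sigma)^*=JE(i\sigma)^*$,
\begin{equation}\label{eq:axis}
T=\beta EJE^*,\qquad K=-i\beta JE^*WE.
\end{equation}
In particular $T$ is self-adjoint. Also $0\le R_0\le\sigma^{-2}$.

Under (A) it will turn out that $K$ is skew-adjoint. For (B) we need two
lemmas.

\begin{lemma}\label{l:sector}
Let $\mct$ be a self-adjoint trace class operator on a Hilbert space, and
let $\mcc$ be an operator with $\|\mcc\|\le2$. Let $0<\gamma\le1$, and let
$t$ be real with $|t|\geq1$. Suppose that
$\Re\langle\mcc h,h\rangle\geq\gamma\|h\|^2$ for all $h$ in the span
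$\mch$ of the eigenvectors of $\mct$ whose eigenvalues have modulus at
least $\gamma/(12|t|)$. Then
$$\log|\det(I+it\mcc\mct)|\geq
L(\mct)-\frac{12|t|}\gamma\sum_j\min(1,s_j(\mct)).$$
\end{lemma}

\begin{proof}
First let $\mct'$ be any self-adjoint operator with range in $\mch$.
Suppose $(I+it\mcc\mct')v=g$, and put $h=t\mct'v$. Then $g=v+i\mcc h$ and
$\langle v,h\rangle$ is real, so
$\gamma\|h\|^2\le|\Im\langle g,h\rangle|$. Hence $\|h\|\le\|g\|/\gamma$
and $\|v\|\le3\|g\|/\gamma$. As $\mct'$ has finite rank, $I+it\mcc\mct'$
is invertible, and its inverse has norm at most $3/\gamma$.

Write $\mct=\mct_1+\mct_2$, where $\mct_1$ is the spectral part of $\mct$
belonging to the eigenvalues of modulus at least $1$. For $0\le s\le1$,
the operator $\mct_1+s\mct_2$ is within $\gamma/(12|t|)$ in norm of an
operator $\mct'$ as above. So the inverse of $I+it\mcc(\mct_1+s\mct_2)$
exists and has norm at most $6/\gamma$. Differentiating the logarithm of
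the determinant with respect to $s$, we get
$$\log|\det(I+it\mcc\mct)|\geq\log|\det(I+it\mcc\mct_1)|
-\frac{12|t|}\gamma\|\mct_2\|_1.$$
Let $n$ be the rank of $\mct_1$, and let $\mcc_1$ be the compression of
$\mcc$ to the range of $\mct_1$. Computing on this range, we have
$$\det(I+it\mcc\mct_1)=\det(\mct_1^{-1}+it\mcc_1)\det\mct_1.$$
There $|\Im\langle(\mct_1^{-1}+it\mcc_1)h,h\rangle|\geq\gamma\|h\|^2$, so
the first factor has modulus at least $\gamma^n$. The second has modulus
$e^{L(\mct)}$. To finish, note that $\log(1/\gamma)\le12|t|/\gamma$ and
$n+\|\mct_2\|_1=\sum_j\min(1,s_j(\mct))$.
\end{proof}

The next lemma says that the relevant eigenvectors are negligible on $G$.
Its proof uses the Remez inequality of Brudnyi and Ganzburg \cite{bg}, in
the following form. Let $0<\kappa<1$, and let $p$ be a polynomial of
degree at most $n$ on $\Real^d$. If $|p|\le A$ on a ball $B'$ outside a
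set of measure at most $\kappa^d|B'|$, then
\begin{equation}\label{eq:remez}
\sup_{B'}|p|\le A\Big(\frac{1+\sqrt\kappa}{1-\sqrt\kappa}\Big)^n.
\end{equation}
(In \cite{bg} the factor multiplying $A$ is the $n$th Chebyshev polynomial
evaluated at $(1+\kappa)/(1-\kappa)$, which is no larger. For complex $p$,
apply the real case to $\Re(e^{i\theta}p)$.)

\begin{lemma}\label{l:shield}
Assume {\rm(B)}, and let $\mct=|V|^{1/2}T|V|^{1/2}$. Let $h$ be a unit
vector in the span of the eigenvectors of $\mct$ whose eigenvalues have
modulus at least $1/\sigma$. Then $\int_G|h|^2\le Ce^{-c\sigma}$ for large
$\sigma$, with constants independent of $h$.
\end{lemma}

\begin{proof}
We may assume $G\neq\emptyset$. We have $h=\mct g$ with $\|g\|\le\sigma$.
By \eqref{eq:axis} and \eqref{eq:Enorm}, $h=|V|^{1/2}u$, where
\begin{equation}\label{eq:u}
u(x)=\int_{\Sphere^{d-1}}e^{-\sigma x\cdot\omega}f(\omega)\,d\omega,
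\qquad\|f\|\le e^{C\sigma}.
\end{equation}
By \eqref{eq:taylor} there is a polynomial $p$ of degree at most
$C_3\sigma$ with $|u-p|\le1$ on $B$, where $C_3$ is independent of
$\sigma$ and $h$.

Let $N\subset B$ be an open neighborhood of $\partial G$ on which $V\neq0$
almost everywhere. Fix $\ell>0$ so that for each $x\in\partial G$ the
closed ball $B_x$ with center $x$ and radius $\ell$ lies in $N$. Fix
$\kappa\in(0,1)$ so small that
$$C_3\log\frac{1+\sqrt\kappa}{1-\sqrt\kappa}\le\frac\ell4.$$
Next fix $\epsilon_1>0$ so that $N\cap\{|V|<\epsilon_1\}$ has measure at
most $\kappa^d|B_x|/2$. Since $\int|V||u|^2=1$, there is a constant $A$,
independent of $\sigma$ and $h$, such that
$\{|V|\geq\epsilon_1,\ |u|>A\}$ also has measure at most
$\kappa^d|B_x|/2$. Thus $|p|\le A+1$ on $B_x$ outside a set of measure at
most $\kappa^d|B_x|$. By \eqref{eq:remez},
$$\sup_{B_x}|u|\le Ce^{\sigma\ell/4},\qquad x\in\partial G.$$
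By \eqref{eq:u}, the mean of $u$ over $\partial B_x$ equals $u(x)$ times
the mean of $e^{\sigma\ell\omega_1}$ over $\Sphere^{d-1}$. The latter mean
is at least $ce^{\sigma\ell/2}$. Therefore $|u|\le Ce^{-\sigma\ell/4}$ on
$\partial G$. Finally, $\Delta u=\sigma^2u$, so $|u|^2$ is subharmonic and
the same bound holds throughout $G$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:det}]
Let $\mcp g(x)=g(-x)$ on $L^2(B)$. Then $\mcp E=EJ$, and $\mcp$ commutes
with $R_0$.

Assume (A), and translate so that $x_0=0$. Then
$$W^*=\overline V(I+R_0\overline V)^{-1}
=(I+\overline VR_0)^{-1}\overline V=\mcp W\mcp,$$
so $\mcp W$ is self-adjoint. By \eqref{eq:axis}, $K=-i\beta E^*\mcp WE$ is
skew-adjoint. Hence
$$|F_{m,V}(i\sigma)|=\prod_j\big(1+m^2s_j(K)^2\big)^{1/2}\geq e^{L(K)},$$
and we can take $V_1=V$.

Now assume (B). We first choose $V_1$. Take $\epsilon_2>0$ so that
$Y=\{|V|\geq\epsilon_2\}$ has positive measure. Since
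$\int|Y\cap(z-Y)|\,dz=|Y|^2>0$, after a translation we may assume that
$Y\cap(-Y)$ has positive measure. Let $V_1$ be $\epsilon_2$ times the
characteristic function of $Y\cap(-Y)$. It is even and nonzero, and
$0\le V_1\le|V|$.

Put $U=V/|V|$ where $V\neq0$, and $U=0$ elsewhere. Then
$W=|V|^{1/2}\mcc|V|^{1/2}$, where
$$\mcc=(I+U|V|^{1/2}R_0|V|^{1/2})^{-1}U,\qquad
\|\mcc-U\|\le C\sigma^{-2}.$$
With $\mct$ as in Lemma \ref{l:shield}, it follows that
$F_{m,V}(i\sigma)=\det(I-im\mcc\mct)$. A unit vector $h$ as in that lemma
vanishes where $V$ does. So, with the sign given by (B), for large
$\sigma$
$$\pm\Re\langle\mcc h,h\rangle\geq
\epsilon-2\int_G|h|^2-C\sigma^{-2}\geq\epsilon/2.$$
If also $\sigma\geq24|m|/\epsilon$, then Lemma \ref{l:sector} applies to
$\pm\mcc$, with $t=\mp m$ and $\gamma=\epsilon/2$. Together with Lemma
\ref{l:decay} it gives
$$\log|F_{m,V}(i\sigma)|\geq L(\mct)-C|m|\sigma^{d-1}.$$

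It remains to show that $s_j(K_{V_1})\le s_j(\mct)$ for all $j$. Set
$\mce=|\beta|^{1/2}V_1^{1/2}E$. By \eqref{eq:axis}, $K_{V_1}$ is a unitary
operator times $\mce^*(I+V_1^{1/2}R_0V_1^{1/2})^{-1}\mce$, and this
operator lies between $0$ and $\mce^*\mce$. So
$s_j(K_{V_1})\le s_j(\mce)^2$. Since $V_1$ is even, $\mce J=\mcp\mce$.
Hence
$$V_1^{1/2}TV_1^{1/2}=(\operatorname{sgn}\beta)\,\mcp\mce\mce^*$$
has singular values $s_j(\mce)^2$. It also equals $q\mct q$, where
$q=(V_1/|V|)^{1/2}$ on $\{V_1\neq0\}$ and $q=0$ elsewhere. As
$0\le q\le1$, we conclude that $s_j(\mce)^2\le s_j(\mct)$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:dense}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Translating $V$ does not change its resonances, so we may assume that the
conclusion of Proposition \ref{p:det} holds. For $m\neq0$ we apply
Proposition \ref{p:zeros} with
$$F=F_{m,V},\qquad\mu=|m|,\qquad\Sigma(\sigma)=L(K_{V_1}(i\sigma)).$$
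The function $F$ is holomorphic in $\Omega(r_0)$. By Lemma \ref{l:decay},
$$\log|F(\lambda)|\le\sum_j\log\big(1+|m|s_j(K(\lambda))\big)
\le C(|\lambda|+\log|m|)^d,$$
which gives (i) for $|\lambda|>r_0|m|$. Condition (ii) is
\eqref{eq:strip}, condition (iii) is Proposition \ref{p:det}, and
condition (iv) is Proposition \ref{p:singular} applied to $V_1$. All four
hold with constants $C_0\geq r_0$, $c_0$ and $M$ which are independent of
$m$.

We obtain a $\delta>0$, independent of $m$, such that for
$r\geq|m|/\delta$ the function $F_{m,V}$ has at least $(\delta r)^d$ zeros
in each component of
$\{\delta r\le|\lambda|\le r,\ \delta\le|\arg\lambda-\pi/2|\le\pi/2-\delta\}$.
These zeros lie in $\Omega(r_0)$, where $I+VR_0(\lambda)$ is invertible.
By Section \ref{s:det}, the map $\lambda\mapsto e^{im\pi}\lambda$ takes
them to resonances in $\Lambda_m$ with the same multiplicities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dense}]
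Choose a bounded open set $G\supset\supp V_0$ such that $w>0$ almost
everywhere in a neighborhood of $\overline G$; if $V_0=0$, take
$G=\emptyset$. Outside $G$, and also near $\partial G$, the potential
$V_0+tw$ equals $tw$. So it is nonzero and satisfies (B) with
$\epsilon=|\Re t|/|t|$. For the density statement, given
$V_0\in C_c^\infty(X)$, choose such a $w$ in $C_c^\infty(X)$ and let
$t\to0$ through positive values.
\end{proof}

For an arbitrary nonzero real potential, every step above remains valid
except Proposition \ref{p:det}. In that case $iK(i\sigma)$ is the product
of two self-adjoint operators which need not commute, and neither of which
need be definite. We do not know whether its large singular values force
$F_{m,V}(i\sigma)$ to be large.

\end{document}
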